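\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\qp}{\mathbb Q_p}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\II}{\mathbb I}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ob}{\overline{\mathfrak b}}
\newcommand{\oB}{\overline B}
\newcommand{\oN}{\overline N}
\newcommand{\tP}{\widetilde\Pi}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\fs}{^{\mathrm{fs}}}
\newcommand{\FS}{^{\mathrm{FS}}}
\newcommand{\mx}{^{\mathrm{max}}}
\newcommand{\hS}{\widehat S(U^p,E)}
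\newcommand{\hot}{\mathop{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\PS}{PS}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\Fil}{Fil}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{coroll}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{hyp}[equation]{Hypothesis}
\newtheorem{rk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The finite slope part for $\GL_n$ in the non-critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r$ be an automorphic Galois representation for a definite unitary group in $n$ variables which is crystabelline, generic and non-critical above $p$, and irreducible over the cyclotomic tower. We determine the largest subrepresentation of the associated space of locally analytic $p$-adic automorphic forms that is built from constituents of principal series of integral weight. It has finite length, and it is a direct sum of copies of an explicit representation depending only on $r$ above $p$. This representation contains that of Breuil and Herzig, and its locally algebraic constituent occurs at least $n!/3^n$ times. For critical crystalline $r$ we prove the same lower bound under the Taylor--Wiles hypotheses.
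\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F/F^+$ be a CM extension with $F^+\ne\mathbb Q$ in which the places $v|p$ split, and fix $\tilde v|v$ for each of them. Let $\hS$ be the Banach space of $p$-adic automorphic forms of tame level $U^p$, with coefficients in a finite extension $E$ of $\qp$, on a totally definite unitary group for $F/F^+$ in $n\ge2$ variables. An absolutely irreducible automorphic representation $r:\Gal(\overline F/F)\to\GL_n(E)$ of level $U^p$ cuts out an admissible locally $\qp$-analytic representation $\hS\an[\m_r]$ of $G=\prod_{v|p}\GL_n(F_{\tilde v})$. We refer to \cite[\S5.2]{BH} for the precise setting.

Define the \emph{finite slope part} $V\FS$ of an admissible locally analytic representation $V$ of $G$ to be the sum of its closed subrepresentations of finite length whose irreducible constituents are all subquotients of principal series induced from locally algebraic characters. For crystalline $r$, Breuil and Herzig \cite[Thm.~1.1]{BH} found an explicit piece of $\hS\an[\m_r]\FS$, and Ding \cite{Ding} and Breuil--Ding \cite{BD} later found further constituents. In this article we compute the whole finite slope part when $r$ is non-critical.

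\medskip

Let $L/\qp$ be finite of degree $d$ and let $\rho:\Gal(\overline L/L)\to\GL_n(E)$ be crystabelline. We assume that $\rho$ is \emph{generic} in the sense of \cite[Hyp.~5.1]{BH}: its Hodge--Tate weights are regular, and its Weil--Deligne representation is the sum of a set $\Omega$ of $n$ distinct characters, no two of which have ratio $|\cdot|_L$. For $\sigma:L\hookrightarrow E$ the space $D_\sigma=D_{\rm dR}(\rho)_\sigma$ is a sum of lines indexed by $\Omega$, so each $I\subseteq\Omega$ gives a subspace $D_{I,\sigma}$. We say that $\rho$ is \emph{non-critical} if each $D_{I,\sigma}$ is complementary to the step of codimension $\#I$ of the Hodge filtration. We then write $p_{I,\sigma}$ for the projector onto $D_{I,\sigma}$ along that step. Let $\pi$ be the irreducible locally algebraic representation attached to $\rho$. We define a representation $\Pi(\rho)\mx$ of $\GL_n(L)$ in three steps (see \S\ref{sec:glue}).
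\begin{enumerate}
\item Let $A$ be the power series ring over $E$ in variables $a_\chi$ ($\chi\in\Omega$) and $y_{I,\sigma}$ ($\varnothing\ne I\subseteq\Omega$), modulo the products $y_{I,\sigma}y_{I',\sigma'}$ with $I\not\subseteq I'$ and $I'\not\subseteq I$. Its irreducible components are indexed by the refinements $\F$ of $\rho$. The component indexed by $\F$ is the deformation space of the character of the diagonal torus attached to $\F$.
\item Let $V_\F$ be the principal series induced from the dual of the universal deformation of that character. There is a unique representation $\tP$ with socle $\pi$ that is the sum of the $V_\F$, and its endomorphism ring is $A$.
\item Let $\fh_\rho\subseteq A$ be the ideal generated by the $a_\chi$ and by the entries of the matrices $\sum_Iy_{I,\sigma}p_{I,\sigma}$. We put $\cH(\rho):=A/\fh_\rho$ and $\Pi(\rho)\mx:=\tP[\fh_\rho]$.
\end{enumerate}
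The representation $\Pi(\rho)\mx$ has finite length, socle $\pi$ and endomorphism ring $\cH(\rho)$, and it contains the representation $\Pi(\rho)\fs$ of \cite{BH}. By Proposition~\ref{prop:size} the multiplicity of $\pi$ satisfies
\begin{equation}\label{eq:bounds}
n!/3^n\le[\Pi(\rho)\mx:\pi]=\dim_E\cH(\rho)\le n!\,d^{n-1}.
\end{equation}

We return to $r$. We write $r_{\tilde v}$ for its restriction at $\tilde v$, $\pi$ for the locally algebraic representation of $G$ attached to $(r_{\tilde v})_v$, and $(\varepsilon^{n-1})$ for the twist by $\varepsilon^{n-1}\circ\det$, where $\varepsilon$ is the cyclotomic character. Let $m:=\dim_E\Hom_G(\pi(\varepsilon^{n-1}),\hS[\m_r])\ge1$.

\begin{thm}[see \S\ref{sec:global}]\label{thm:main}
Suppose that each $r_{\tilde v}$ is crystabelline, generic and non-critical, and that $r|_{\Gal(\overline F/F(\zeta_{p^\infty}))}$ is absolutely irreducible. Then
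\[
\hS\an[\m_r]\FS\cong\Big(\hot_{v|p}\Pi(r_{\tilde v})\mx(\varepsilon^{n-1})\Big)^{\oplus m}.
\]
\end{thm}

No assumption is made on $p$, on $U^p$ or on the residual representation, and the socle conjecture is not assumed. The irreducibility condition is only used to quote Thorne's vanishing theorem for the adjoint Selmer group \cite{Thorne}. It is automatic if $r$ is crystalline and $p$ is unramified in $F$ (Remark~\ref{rk:auto}).

For non-critical $\rho$ the largest subrepresentation known before is Ding's $\pi_1(\rho)$ \cite{Ding}, an extension of $d(2^n-\frac{n(n+1)}2-1)$ copies of $\pi$ by $\Pi(\rho)\fs$. Theorem~\ref{thm:main} shows that there are no further constituents for $n\le3$. For every $n\ge4$ there are new ones, and for $n\ge6$ some of the new ones are locally algebraic (\S\ref{sec:examples}). By \eqref{eq:bounds} the multiplicity of $\pi$ grows factorially with $n$, and not just exponentially. The theorem also shows what the finite slope part cannot see. The results of \cite{Ding} and \cite{BD} recover the filtered spaces $D_\sigma$ one embedding at a time, which does not determine $\rho$ in general if $L\ne\qp$. The representation $\Pi(\rho)\mx$ depends on nothing more (Remark~\ref{rk:hodge}).

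When $r$ is critical we are not able to determine the finite slope part, nor to show that it only depends on the $r_{\tilde v}$. We do prove the following lower bound, in the whole range in which \cite[Thm.~1.1]{BH} is unconditional.

\begin{thm}[see Theorem~\ref{thm:critical}]\label{thm:introcrit}
Suppose that each $r_{\tilde v}$ is crystalline and generic, and that the Taylor--Wiles hypotheses of \cite[Thm.~5.11]{BH} hold. Then $\hS\an[\m_r]\FS$ has a subrepresentation of finite length in which $\pi(\varepsilon^{n-1})$ occurs at least $m\prod_{v|p}\lceil n!/3^n\rceil$ times.
\end{thm}

The proof of Theorem~\ref{thm:main} has two halves. The first embeds $\Pi(\rho)\mx$. It carries out to all orders what Ding does to first order: Emerton's adjunction gives maps from the deformed principal series, these are glued, and one takes the kernel of $\m_r$. We compute this kernel with Fontaine's operator on $D_{\rm pdR}$, as used in \cite{BHS3}; compare also the first order description of the Hodge filtration in \cite{BD}. The second half shows that nothing can be added. We express the derived Jacquet modules of Orlik--Strauch representations through perverse sheaves on a flag variety, in which the refinements become the Borel subgroups containing a fixed torus. A transversality argument shows that $\tP$ can only be extended by constituents attached to simple reflections. These are then excluded by studying how two Schubert divisors meet.

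A locally algebraic constituent outside the socle was first found by Hellmann, Hernandez and Schraen \cite{HHS}. Our computation of derived Jacquet modules (Lemma~\ref{lm:geometric}) is a variant of the geometric lemma of Bernstein and Zelevinsky, and it is close to the computation of $\Ext$ groups by Breuil and Qian \cite[\S4.5]{BQ}. The use of a Selmer group to control the local ring of an eigenvariety follows Bella\"iche and Chenevier \cite{BC}.

\subsection{Notation}

We fix finitely many finite extensions $L_v$ of $\qp$ and put $G=\prod_v\GL_n(L_v)$. We assume that $\Sigma_v=\Hom_{\qp}(L_v,E)$ has $[L_v:\qp]$ elements, and put $\Sigma=\coprod_v\Sigma_v$ and $\underline W=\prod_\Sigma S_n$. The simple reflections of $\underline W$ are written $s_{i,\sigma}$. We denote by $T$, $B$ and $\oB=T\oN$ the diagonal, lower triangular and upper triangular subgroups of $G$. Lie algebras are taken over $\qp$ and tensored with $E$, so that $\g=\bigoplus_\Sigma\g_\sigma$. Inductions are unnormalised and locally $\qp$-analytic, or smooth if they carry the superscript $\infty$. We fix a compact open subgroup $\oN_0$ of $\oN$, and let the monoid $T^+=\{t:t\oN_0t^{-1}\subseteq\oN_0\}$ act on $\oN_0$-invariants by the unnormalised Hecke action of \cite[\S4]{BH}. We write $[V:C]$ for a Jordan--H\"older multiplicity, $V[\fc]$ for the subobject killed by an ideal $\fc$, and $R^\vee$ for the continuous dual of a complete local $E$-algebra $R$.

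\section{Preliminaries}\label{sec:prelim}

We compute two kinds of Lie algebra cohomology of Orlik--Strauch representations.

\subsection{Refinements and principal series}

Fix a family $\rho=(\rho_v)_v$ of generic crystabelline representations of dimension $n$, with sets of characters $\Omega_v$, and let $\Omega=\coprod_v\Omega_v$. The Hodge filtration plays no role before \S\ref{sec:def}.

A \emph{vertex} is a non-empty subset $I$ of some $\Omega_v$. In a pair $(I,\sigma)$ we always take $\sigma\in\Sigma_v$ for the same $v$, and we call the pair a \emph{label} if $I\ne\Omega_v$. Two vertices are \emph{compatible} if one contains the other or if they belong to different $v$. A \emph{face} is a set of pairwise compatible vertices containing $\cP_0:=\{\Omega_v\}_v$. The maximal faces are the \emph{refinements}; they amount to an ordering of each $\Omega_v$. A face cuts $\Omega$ into \emph{blocks}, and the refinements containing it correspond to the orderings of these blocks.

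For $w\in\underline W$ and a refinement $\F$, let $\eta(w,\F)$ be the character of $T$ defined in \cite[\S5.1]{BH}. Its algebraic part is $w\cdot\lambda$, where $\lambda$ is the $\oB$-dominant weight given by the Hodge--Tate weights and the dot action is relative to $\oB$. Its smooth part is $\psi_\F=\bigotimes_{v,i}\chi_{v,i}|\cdot|_{L_v}^{i-n}$, where $\chi_{v,1},\dots,\chi_{v,n}$ is the ordering $\F$. Put $\PS(w,\F)=\Ind_B^G\eta(w,\F)$. We recall from \cite{OS} and \cite[Lemmas 2.10 and 5.5]{BH}:
\begin{itemize}
\item $\PS(w,\F)$ has an irreducible socle $C(w,\F)$, and its other constituents are the $C(w',\F)$ with $w'>w$. The representation $\pi:=C(1,\F)=L(\lambda)\otimes\pi^\infty$ is locally algebraic and independent of $\F$.
\item For a label $(I,\sigma)$, the representation $C_{I,\sigma}:=C(s_{\#I,\sigma},\F)$ is independent of $\F\ni I$. It occurs once in $\PS(1,\F)$ if $I\in\F$, and not at all otherwise. The socle of $\PS(1,\F)/\pi$ is the sum of the $C_{I,\sigma}$ with $I\in\F$ (use the BGG resolution).
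\end{itemize}
We let $\cE_{I,\sigma}\subseteq\PS(1,\F)$ be the resulting non-split extension of $C_{I,\sigma}$ by $\pi$.

Let $\C$ be the abelian category of admissible locally analytic representations of $G$ of finite length with constituents among the $C(w,\F)$. By an \emph{object} we mean an ind-object of $\C$, and we extend functors to objects by passing to the limit. Objects form a locally finite Grothendieck category. Thus each irreducible $C$ has an injective hull $\II_C$, and
\[
\omega_C(V):=\Hom(V,\II_C)^*\qquad(V\in\C)
\]
is an exact functor with $\dim\omega_C(V)=[V:C]$. We abbreviate $\II=\II_\pi$ and $\omega=\omega_\pi$.

\subsection{Lie algebra cohomology}

All cohomology groups are taken without topology. A $p$-adic Lie group acts smoothly on the cohomology of its Lie algebra with values in a locally analytic representation, as one sees by integrating Cartan's homotopy formula. In particular $H^i(V):=\Ext^i_\g(L(\lambda),V)$ is a smooth representation of $G$.

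Let $P\supseteq B$ be a parabolic subgroup, and let $\tau$ be an admissible representation of its Levi quotient on which the Lie algebra acts locally finitely. Then
\begin{equation}\label{eq:shapiro}
H^i(\Ind_P^G\tau)\cong\big(\Ind_P^G\Ext^i_{\mathrm{Lie}\,P}(L(\lambda),\tau)\big)^\infty .
\end{equation}
Indeed, both sides are the global sections of equivariant sheaves on $P\backslash G$, and restriction of cochains is an isomorphism on stalks by the Poincar\'e lemma for germs of analytic functions.

\begin{lm}\label{lm:kostant}
We have $H^i(C(w,\F))=0$ for $i<\ell(w)$, and $H^{\ell(w)}(C(w,\F))$ embeds in $\pi^\infty$.
\end{lm}
\begin{proof}
This holds for $\PS(w,\F)$ by \eqref{eq:shapiro} and Kostant's theorem. It follows for $C(w,\F)$ by descending induction on $w$.
\end{proof}

For a locally algebraic character $\eta$ of $T$, let $J^i_\eta(V)$ be the localisation of the $E[T]$-module $H^i(\ob,V\otimes\eta^{-1})_{\oN}$ at the modulus character $\delta_{\oB}$. Coinvariants are exact on smooth representations of $\oN$, so the $J^i_\eta$ form a $\delta$-functor. We put $J^i_{w,\F}=J^i_{\eta(w,\F)}$. If $H^0(\ob,V\otimes\eta^{-1})_{\oN}$ is finite-dimensional, then
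\begin{equation}\label{eq:eigen}
J^0_\eta(V)\ne0\iff\Hom_{T^+}(\eta,V^{\oN_0})\ne0 .
\end{equation}
Indeed, the $\oN_0$-invariants then surject onto the coinvariants. A strictly contracting element of $T^+$ is locally nilpotent on the kernel and invertible on the image, so this surjection has a $T^+$-equivariant splitting.

We write $\OS(M,\psi)$ for the Orlik--Strauch representation $\F_B^G(M,\psi)$, where $M\in\mathcal O^{\mathfrak b}_{\rm alg}$ and $\psi$ is a smooth character of $T$. Let $M^*$ be the space of $\mathfrak t$-finite vectors in the contragredient of $M$. For a permutation matrix $u\in G$ let $(M^*)^u$ be its pullback by $\mathrm{Ad}(u)$. Let $\psi_u$ be the character by which the cell $Bu\oB$ contributes to the $\oN$-coinvariants of $(\Ind_B^G\psi)^\infty$.

\begin{lm}\label{lm:geometric}
For every algebraic character $\mu$, the $T$-module $H^i(\ob,\OS(M,\psi)\otimes\mu^{-1})_{\oN}$ has a filtration with finite-dimensional graded pieces $H^i(\ob,(M^*)^u\otimes\mu^{-1})$, on which $T$ acts by $\psi_u$.
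\end{lm}
\begin{proof}
The representation $V=\OS(M,\psi)$ is cut out in a locally analytic induction by differential equations. So it is the space of sections of an equivariant sheaf on $B\backslash G$. This space is profinite, hence $H^i(\ob,V\otimes\mu^{-1})$ is the space of sections of a $\oB$-equivariant sheaf whose stalks are the cohomology groups of the stalks of $V\otimes\mu^{-1}$.

Let $h\in\mathfrak t$ be the derivative of a strictly dominant cocharacter. Taylor expansion identifies the stalk $V_1$ at the origin with the space of convergent series $\sum_jf_j$, where $f_j\in M^*$ has $h$-eigenvalue $j\in\mathbb Z$. Dividing $f_j$ by $j-k$ preserves convergence on a smaller neighbourhood. So $h-k$ is bijective on $V_1/M^*$ for all $k\in\mathbb Z$. The stalk at $u$ is $V_1^u$. The element $u^{-1}hu\in\ob$ acts on the cochains of $(V_1/M^*)^u\otimes\mu^{-1}$ by a map that is both bijective and null-homotopic. The cohomology of the stalk at $u$ is therefore $H^i(\ob,(M^*)^u\otimes\mu^{-1})$.

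This group is computed by the cochains of weight zero. Hence it is finite-dimensional, and $t\in T$ acts on it by $\psi(utu^{-1})$. The stabiliser of $u$ in $\oN$ is generated by commutators with $T$, so it acts trivially. On the cell of $u$ our sheaf is thus a sum of copies of the sheaf that defines $(\Ind_B^G\psi)^\infty$. We conclude by the Bruhat filtration.
\end{proof}

\subsection{Schubert varieties}

For $\sigma\in\Sigma_v$ let $D_\sigma$ be the vector space with basis $(e_\chi)_{\chi\in\Omega_v}$, and let $D_{I,\sigma}$ be the span of the $e_\chi$ with $\chi\in I$. Let $X$ be the product of the flag varieties of the $D_\sigma$, viewed over $\mathbb C$ through an embedding of $E$. A refinement $\F$ defines a Borel subgroup $B_\F$ of $\prod_\sigma\GL(D_\sigma)$. By ordering the bases, it also defines an isomorphism $\g\cong\bigoplus_\sigma\mathfrak{gl}(D_\sigma)$ which takes $\ob$ to $\mathrm{Lie}\,B_\F$. Let $X_{w,\F}$ be the $B_\F$-orbits in $X$, indexed so that $X_{w,\F}$ has codimension $\ell(w)$ and corresponds to the highest weight $w\cdot\lambda$. For a label $(I,\sigma)$ let $Z_{I,\sigma}$ be the divisor of flags whose step of codimension $\#I$ in $D_\sigma$ meets $D_{I,\sigma}$. It is the closure of $X_{s_{\#I,\sigma},\F}$ for any $\F\ni I$.

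We say that $V$ is \emph{of type $\F'$} if $V=\OS(M,\psi_{\F'})$ and $M^*$ has the infinitesimal character of $L(\lambda)$. We then view $M^*$ as a $\bigoplus_\sigma\mathfrak{gl}(D_\sigma)$-module using $\F'$. The Beilinson--Bernstein and Riemann--Hilbert equivalences \cite[Chapters 7, 11, 12]{HTT} turn it into a perverse sheaf $\cV$ on $X$. We shift degrees so that $\pi$ gives the constant sheaf in degree $0$. The representation $C(w,\F')$ gives the intersection complex of the closure of $X_{w,\F'}$, and $\PS(1,\F')$ gives the derived direct image of the constant sheaf on the open cell.

We will use the following form of the cosupport condition. Let $\iota$ be the inclusion of a locally closed subvariety whose intersection with the support of $\cV$ has codimension at least $c$ in $X$. Then $\iota^!\cV$ lies in degrees $\ge c$. It lies in degrees $\ge c+1$ if moreover $\cV$ is an intersection complex with support of codimension less than $c$.

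\begin{coroll}\label{cor:sheaf}
Let $V$ be of type $\F'$, and let $\iota$ be the inclusion of $X_{w,\F}$.
\begin{enumerate}
\item If $H^{i+\ell(w)}(X_{w,\F},\iota^!\cV)=0$ for all $i\le k$, then $J^i_{w,\F}(V)=0$ for all $i\le k$.
\item We have $J^0_{w,\F}(C(w,\F))\ne0$. If $\eta$ is not of the form $\eta(w,\F)$, then all $J^i_\eta$ vanish on $\C$.
\end{enumerate}
\end{coroll}
\begin{proof}
For $\psi=\psi_{\F'}$ the $\psi_u$ are the characters $\psi_\F\delta_{\oB}$, and they are pairwise distinct. By Lemma~\ref{lm:geometric}, $J^i_{w,\F}(V)$ is therefore the $i$-th $\Ext$ group, over $\bigoplus_\sigma\mathfrak{gl}(D_\sigma)$, from the Verma module for $B_\F$ of highest weight $w\cdot\lambda$ to $M^*$. This gives (ii), on considering infinitesimal characters.

The Verma module corresponds to $\iota_!\mathbb C[-\ell(w)]$. Its $\Ext$ groups with $M^*$ in the category of modules with fixed infinitesimal character are thus the groups $H^{i+\ell(w)}(X_{w,\F},\iota^!\cV)$. The enveloping algebra is free over its centre. So the terms of the change of rings spectral sequence are these groups tensored with exterior powers of a fixed vector space, and (i) follows.
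\end{proof}

Two labels $(I,\sigma)$ and $(I',\sigma')$ are \emph{adjacent} if $\sigma=\sigma'$ and $\#I=\#I'=\#(I\cap I')+1$. They are \emph{distant} if they are not adjacent and $I$, $I'$ are not compatible. Dualising in category $\mathcal O$ the module that gives $\cE_{I',\sigma'}$, we get an extension $\cE'_{I',\sigma'}$ of $\pi$ by $C_{I',\sigma'}$, of type $\F'$ for some $\F'\ni I'$. It does not split, since its stalks have no non-zero $\g$-finite vectors.

\begin{lm}\label{lm:distant}
Let $(I,\sigma)$ and $(I',\sigma')$ be distant, $\F\ni I$ and $s=s_{\#I,\sigma}$. Then $J^1_{s,\F}(V)=0$ in each of the following cases:
\begin{enumerate}
\item $V=C(w,\F')$ with $\ell(w)\ge2$ and $X_{w,\F'}\subseteq Z_{I',\sigma'}$;
\item $V=\cE'_{I',\sigma'}$.
\end{enumerate}
\end{lm}
\begin{proof}
Put $Z=Z_{I,\sigma}$ and $Z'=Z_{I',\sigma'}$, and let $\iota$ be the inclusion of $X_{s,\F}$.

\emph{Step 1:} No $X_{w,\F'}$ with $\ell(w)=2$ lies in $Z\cap Z'$. Number each $\Omega_v$ according to $\F'$, and apply the usual criterion for a Pl\"ucker coordinate to vanish on a Schubert cell. If $w$ is a product of two commuting simple reflections, then the cell lies in exactly two of our divisors, and their vertices belong to $\F'$. Otherwise $w$ is a product of $s_{i,\tau}$ and $s_{i+1,\tau}$, and all divisors containing the cell have embedding $\tau$. Their vertices are either $\{1,\dots,i+1\}$ and its subsets of cardinality $i$, or $\{1,\dots,i\}$ and its supersets of cardinality $i+1$. In no case are two of these labels distant.

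It follows that in case (i) the complex $\iota^!\cV$ lies in degrees $\ge3$, and Corollary~\ref{cor:sheaf} applies.

\emph{Step 2:} The divisors $Z$ and $Z'$ are smooth and transverse at some point of $X_{s,\F}\cap Z'$. By Step~1 no component of $Z\cap Z'$ lies in $Z\setminus X_{s,\F}$, so it is enough to find such a point in $Z\cap Z'$. This is clear if $\sigma\ne\sigma'$.

Otherwise represent flags by invertible matrices with rows indexed by $\Omega_v$. Then $Z$ is defined by the minor on the rows $I$ and the first $\#I$ columns, and similarly for $Z'$. Choose $\chi\in I\setminus I'$ and $\chi'\in I'\setminus I$, and fix the other $n-2$ rows generically. The first minor becomes a non-zero linear form $\phi$ in the row $\chi$, and the second a non-zero linear form $\phi'$ in the row $\chi'$. If these forms were proportional, they would involve the same columns and kill the same fixed rows, and the labels would be adjacent. So $\ker\phi\ne\ker\phi'$. The images of these two hyperplanes in the two-dimensional quotient by the fixed rows are non-zero and span it. Hence $\ker\phi\times\ker\phi'$ contains an invertible matrix, and the two minors have independent differentials there.

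\emph{Step 3:} In case (ii), $\cV$ is a non-split extension of the constant sheaf by the intersection complex of $Z'$. The functor $\iota^!$ takes the former to $\mathbb C[-2]$ and the latter to degrees $\ge3$. So $H^i(X_{s,\F},\iota^!\cV)$ vanishes for $i\le1$, and for $i=2$ it embeds in $H^0(X_{s,\F},\mathbb C)$. Near the point of Step~2, $\cV$ is the extension by zero of the constant sheaf on the complement of $Z'$. By transversality the same is true of $\iota^!\cV[2]$. A non-zero constant function therefore does not lift, and we conclude by Corollary~\ref{cor:sheaf}.
\end{proof}

\section{Gluing principal series}\label{sec:glue}

We construct the object $\tP$, prove a vanishing result for its cohomology (Proposition~\ref{prop:glue}), and define $\Pi(\rho)\mx$.

\subsection{The universal amalgam}

Let $\Lambda$ be the quotient of $E[[y_{I,\sigma}]]$, where $I$ runs over all vertices, by the products $y_{I,\sigma}y_{I',\sigma'}$ with $I$, $I'$ incompatible. Let $A=\Lambda[[a_\chi:\chi\in\Omega]]$, with maximal ideal $\m_A$. For a face $\cP$ let $\Lambda_\cP$ and $A_\cP$ be the quotients by the $y_{I,\sigma}$ with $I\notin\cP$. These are power series rings, and by looking at monomials we see that $\Lambda=\varprojlim_\cP\Lambda_\cP$ and $A=\varprojlim_\cP A_\cP$. With $\log p=0$, put
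\[
\kappa_\chi(x)=\exp\Big(a_\chi\,\mathrm{val}(x)+\sum_{I\ni\chi}\sum_\sigma y_{I,\sigma}\,\sigma(\log x)\Big)\qquad(\chi\in\Omega_v,\ x\in L_v^\times).
\]
Ordering the $\kappa_\chi$ by a refinement $\F$ gives a character $\kappa_\F:T\to A_\F^\times$, which is the universal deformation of the trivial character. For an $\m_A$-power torsion $A_\F$-module $Y$, on which $T$ acts through $\kappa_\F$, put
\[
V_\F(Y):=\Ind_B^G(\eta(1,\F)\otimes Y).
\]
Let $V^{\min}_\F(Y)$ be the subobject generated by the space $\C^\infty_c(\oN,\eta(1,\F)\otimes Y)$ of locally constant functions supported in the open cell. By d\'evissage on $Y$, the quotient $V_\F(Y)/V_\F^{\min}(Y)$ has no constituent $\pi$.

A face $\cP\subseteq\F$ defines a parabolic subgroup $P\supseteq B$ with Levi subgroup $M_P$. Over $A_\cP$, the character $\kappa_\F$ is the product of an unramified character $\kappa'$ and a character $\kappa''$ of $M_P$. If $Y$ is an $A_\cP$-module we get a subobject
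\[
V_\cP(Y):=\Ind_P^G\Big(L_P(\lambda)\otimes\kappa''\big(\Ind_{B\cap M_P}^{M_P}\psi_\F\kappa'\otimes Y\big)^\infty\Big)
\]
of $V_\F(Y)$ containing $V^{\min}_\F(Y)$. Here $L_P(\lambda)$ is the algebraic representation of $M_P$ of highest weight $\lambda$. By genericity the smooth intertwining operators are defined and invertible over $A_\cP$. So the exact functor $V_\cP(-)$ is independent of $\F\supseteq\cP$ up to isomorphism. We put $V_\cP:=V_\cP(A_\cP^\vee)$.

\begin{lm}\label{lm:rigid}
The socle of $V_\cP$ is $\pi$. For every proper ideal $\fc$ of $A_\cP$, the module $\Hom(V_\cP[\fc],\II)$ is free of rank one over $A_\cP/\fc$, generated by any injection.
\end{lm}
\begin{proof}
By d\'evissage the socle is $\pi$-isotypic. The Jacquet module of $\pi^\infty$ is a direct sum of distinct characters, so Frobenius reciprocity shows that $\Hom(\pi,V_\F)$ is a line. For the second claim we may assume that $\fc$ has finite codimension. Then $A_\cP/\fc$ acts faithfully on $V_\cP[\fc]=V_\cP((A_\cP/\fc)^\vee)$, and its dimension is $[V_\cP[\fc]:\pi]=\dim\Hom(V_\cP[\fc],\II)$.
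\end{proof}

Any two embeddings $V_\cP\hookrightarrow\II$ thus differ by a unit of the commutative ring $A_\cP$. So $V_\cP$ is a well-defined subobject of $\II$ with a well-defined action of $A$, and for $\cP\subseteq\cP'$ we have an $A$-linear inclusion $V_\cP\subseteq V_{\cP'}$. We define
\[
\tP:=\sum_\F V_\F,\qquad\Pi\fs:=\sum_\F V_\F(E)\qquad\text{inside }\II.
\]
For one place $v$ and non-critical $\rho$, the second object is $\Pi(\rho)\fs$ of \cite[Def.~5.7]{BH}. Let $K^\bullet$ be the complex whose term $K^{-i}$ is the sum of the $V_\cP$ over the faces of codimension $i$ in a refinement. Its differentials are the inclusions, with the usual simplicial signs.

\begin{prop}\label{prop:glue}\
\begin{enumerate}
\item The complex $K^\bullet$ is a resolution of $\tP$. The ring $A$ acts on $\tP$, and $\Hom(\tP,\II)=A$. In particular $\omega(\tP)=A^\vee$.
\item We have $J^i_{w,\F}(\tP)=0$ for $i<\ell(w)$, and $J^0_{w,\F}(\Pi\fs)=J^1_{w,\F}(\Pi\fs)=0$ for $w\ne1$.
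\item We have $\Hom(\pi,\II/\tP)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $w$ and $\F$, and let $\iota$ be the inclusion of $X_{w,\F}$.

\emph{Step 1:} Let $\cQ$ be a face of codimension $c$ in a refinement $\F'$. Let $K(\cQ,\F')$ be the complex formed in the same way as $K^\bullet$ from the $V_\cP(E)$ with $\cQ\subseteq\cP\subseteq\F'$. We show that its cohomology is a single representation $W$, in degree $0$. We also show that
\begin{equation}\label{eq:transverse}
J^i_{w,\F}(W)=0\quad\text{for }i<\ell(w)+c
\end{equation}
if $\F$ and $\F'$ induce opposite orders on each block of $\cQ$.

Put $Z_I=\bigcup_\sigma Z_{I,\sigma}$ (empty if $I=\Omega_v$), and let $j_\cP$ be the inclusion of $U_\cP=X\setminus\bigcup_{I\in\cP}Z_I$. The representation $V_\cP(E)$ is of type $\F'$. It comes from a parabolic Verma module, and its perverse sheaf is $Rj_{\cP*}\mathbb C$. Let $Z$ be the intersection of the $c$ divisors $Z_I$ with $I\in\F'\setminus\cQ$. If a cell $X_{w',\F'}$ lies in $Z$, then $w'$ involves at least $c$ different simple reflections. So $Z$ is a set-theoretic complete intersection of codimension $c$. Our complex corresponds to the \v Cech complex that computes the local cohomology of $U_\cQ$ along $Z$. It is therefore exact except in degree $0$, and $W$ corresponds to $Rj_{\cQ*}\mathcal W$ for a perverse sheaf $\mathcal W$ on $U_\cQ$ supported in codimension $c$.

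Let $\underline M\subseteq\prod_\sigma\GL(D_\sigma)$ be the Levi subgroup given by the blocks of $\cQ$, and let $q$ be the smooth projection from $U_\cQ$ to the flag variety of $\underline M$. Then $\mathcal W$ is the pullback by $q$ of a complex that is constructible for the orbits of $B_{\F'}\cap\underline M$. The variety $X_{w,\F}\cap U_\cQ$ is stable under $B_\F\cap\underline M$, and under our assumption this is the opposite Borel subgroup of $\underline M$. So this variety is transverse to all strata of $\mathcal W$. Hence $\iota^!\mathcal W=\iota^*\mathcal W[-2\ell(w)]$, which lies in degrees $\ge c+2\ell(w)$. As $\iota^!$ commutes with $Rj_{\cQ*}$, Corollary~\ref{cor:sheaf} gives \eqref{eq:transverse}.

\emph{Step 2:} We filter $K^\bullet$. Among the refinements containing a face $\cP$ there is a unique one $\F'$ that is farthest from $\F$; it reverses the order of $\F$ on each block. The faces giving a fixed $\F'$ are those with $\cQ(\F')\subseteq\cP\subseteq\F'$, where the blocks of $\cQ(\F')$ are the maximal intervals of $\F'$ that are decreasing for $\F$. Enlarging $\cP$ either keeps $\F'$ or brings it closer to $\F$. Listing the $\F'$ by increasing distance, we obtain a filtration of $K^\bullet$ by subcomplexes. Its graded piece $K_{\F'}$ is formed by the $V_\cP$ with $\cQ(\F')\subseteq\cP\subseteq\F'$.

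Next list the monomials of $A$ by increasing degree, and filter each $A_\cP^\vee$ by the dual basis. A monomial contributes $V_\cP(E)$ if its vertices all lie in $\cP$, and $0$ otherwise. So $K^\bullet$ has an exhaustive filtration whose non-zero graded pieces are complexes $K(\cQ,\F')$ with $\cQ\supseteq\cQ(\F')$. By Step~1, the cohomology of $K^\bullet$ is a single object $\tP'$, in degree $0$, and $J^i_{w,\F}(\tP')=0$ for $i<\ell(w)$.

The monomial $1$ gives a subobject $\Pi'$ of $\tP'$, filtered by the cohomology of the complexes $K(\cQ(\F'),\F')$. For $\F'\ne\F$ we have $c\ge1$. For $\F'=\F$ we get $\PS(1,\F)$, for which $\iota^!\cV=0$ if $w\ne1$. So $J^0_{w,\F}(\Pi')=J^1_{w,\F}(\Pi')=0$ for $w\ne1$.

\emph{Step 3:} We show that $H^0(\tP')=H^0(V_\F)$ and $H^1(\tP')=0$. Let $\mathfrak s_\cP$ be the derived Lie algebra of $M_P$. The centre of $\mathrm{Lie}\,M_P$ acts on $\Lambda_\cP^\vee$ through a regular system of parameters of $\Lambda_\cP$. So \eqref{eq:shapiro} and Kostant's theorem give
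\[
H^q(V_\cP)\cong H^0(V_{\cP_0})\otimes H^q(\mathfrak s_\cP,E).
\]
For the faces of a given refinement, the inclusions of the $V_\cP$ induce the restriction maps on the right. In particular $H^1(V_\F)=0$.

Let $\F'\ne\F$, and view $\Delta=\F'\setminus\cQ(\F')$ as a non-empty set of simple roots of $G$. By Step~2 and the hypercohomology spectral sequence, it is enough to prove the following. Consider the cube of graded spaces $H^*(\mathfrak s_{\F'\setminus\Delta'},E)$ for $\Delta'\subseteq\Delta$, with $\Delta'$ placed in degree $-\#\Delta'$. Then its total complex has no cohomology in degrees $\le1$.

The Dynkin diagram $\underline\Delta'$ of $\mathfrak s_{\F'\setminus\Delta'}$ is a union of segments. The cohomology of this Lie algebra is the exterior algebra on the alternating trace forms $\mathrm{tr}_{\gamma,k}$ of degree $2k+1$, where $\gamma$ is a component of $\underline\Delta'$ and $1\le k\le\#\gamma$. Restriction takes $\mathrm{tr}_{\gamma,k}$ to the sum of the $\mathrm{tr}_{\gamma',k}$ with $\gamma'\subseteq\gamma$. Let $R_{\Delta'}$ be the free graded-commutative algebra with a generator $e_S$ of degree $2\#S+1$ for each non-empty interval $S\subseteq\underline\Delta'$, and a generator $f_S$ of degree $2\#S$ for each interval with $\#S\ge2$. Put $df_S=0$ and $de_S=f_{S^+}-f_{S^-}$. Here $S^+$ and $S^-$ are $S$ extended by one step to the right and to the left, and a term is omitted if it leaves $\underline\Delta'$. The map $\mathrm{tr}_{\gamma,k}\mapsto\sum_{S\subseteq\gamma,\,\#S=k}e_S$ is a quasi-isomorphism on generators, hence on the algebras. It is compatible with restriction, which kills the generators that leave the smaller diagram.

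Now filter the cube of the $R_{\Delta'}$ by internal degree. A monomial contributes an acyclic cube unless its intervals cover $\Delta$. In that case it contributes one class, of total degree at least $\max(2\#\Delta,3)-\#\Delta\ge2$, as required.

\emph{Step 4:} By Step~2, applied to all $(w,\F)$, and Corollary~\ref{cor:sheaf}(ii), the socle of $\tP'$ is $\pi$-isotypic. By Step~3 it lies in $V_\F$, so it is $\pi$. Hence $\tP'\to\II$ is injective, $\tP'=\tP$ and $\Pi'=\Pi\fs$. By Lemma~\ref{lm:rigid} we have $\Hom(\tP,\II)=\varprojlim A_\cP=A$. This proves (i) and (ii).

By exactness of the Jacquet functor, a smooth representation of finite length with all constituents $\pi^\infty$ is induced from the $\psi_\F$-part of its Jacquet module. So an object on which $\g$ acts through a sum of copies of $L(\lambda)$ is of the form $V_{\cP_0}(Y)$ for an $E[[a_\chi]]$-module $Y$. With Lemma~\ref{lm:rigid} this gives $H^0(\II)=H^0(\tP)$. As $H^1(\tP)=0$, we get $H^0(\II/\tP)=0$, which proves (iii).
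\end{proof}

\subsection{The representation $\Pi(\rho)\mx$}\label{sec:def}

From now until the end of \S\ref{sec:fs} we assume that each $\rho_v$ is non-critical. Let $\RR$ be the Robba ring of $L_v$ with coefficients in $E$. We have $D_{\rm rig}(\rho_v)[1/t]\cong\bigoplus_\chi\RR(\chi)[1/t]$, and we use this decomposition to identify $D_{\rm dR}(\rho_v)_\sigma$ with $D_\sigma$. Let $\Fil^{(j)}_\sigma$ be the step of codimension $j$ of the Hodge filtration, and let $p_{I,\sigma}$ be the projector onto $D_{I,\sigma}$ along $\Fil_\sigma^{(\#I)}$.

\begin{df}
Let $\mathfrak l\subseteq\Lambda$ be the ideal generated by the entries of the matrices $\sum_Iy_{I,\sigma}p_{I,\sigma}$ for $\sigma\in\Sigma$, and let $\fh_\rho=\mathfrak lA+(a_\chi)_\chi$. We put $\cH(\rho):=A/\fh_\rho$ and $\Pi(\rho)\mx:=\tP[\fh_\rho]$.
\end{df}

The diagonal entries of these matrices are the sums $\sum_{I\ni\chi}y_{I,\sigma}$. Together with the $a_\chi$ they generate an ideal $\mathfrak d\subseteq\fh_\rho$ that does not depend on the Hodge filtration. It maps onto the maximal ideal of each $A_\F$, so it has finite codimension. Thus $\cH(\rho)$ is a finite-dimensional graded algebra.

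\begin{lm}\label{lm:finite}
The objects $\Pi\fs\subseteq\Pi(\rho)\mx\subseteq\tP[\mathfrak d]$ have finite length. We have $\omega(\Pi(\rho)\mx)=\cH(\rho)^\vee$, $\End(\Pi(\rho)\mx)=\cH(\rho)$ and $\Pi(\rho)\mx\cong\hot_v\Pi(\rho_v)\mx$.
\end{lm}
\begin{proof}
Each $\omega_C(V_\F)$ is an $\m_A$-power torsion module with finite-dimensional $\m_A$-torsion, so it is artinian. The same is then true of $\omega_C(\tP)$, and $\omega_C(\tP)[\mathfrak d]$ is finite-dimensional. This gives the first claim. The next two follow from Proposition~\ref{prop:glue}(i).

Let $K_v^\bullet$ and $\tP_v$ be the analogues of $K^\bullet$ and $\tP$ for the single place $v$. The functor $\hot$ is exact and commutes with induction \cite[Cor.~2.2, Lemma~2.8]{BH}. So $\hot_v\tP_v$ is resolved by $\hot_vK_v^\bullet$, which has the same terms as $K^\bullet$. Steps 1--3 above only use the maps between the faces of one refinement at a time, so they apply to this complex. They show that $\hot_v\tP_v$ has socle $\pi$. Being the sum of the $V_\F$, it is $A$-linearly isomorphic to $\tP$. Now take the kernel of $\fh_\rho$.
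\end{proof}

\section{An adjunction}\label{sec:adjunction}

We embed $\Pi(\rho)\mx$ in eigenspaces, in an axiomatic setting which covers both completed cohomology and its patched version (Proposition~\ref{prop:embedding}).

\medskip

Let $\Pi$ be an admissible Banach representation of $G$ whose restriction to some compact open subgroup $H$ is a finite direct sum of copies of $\C^0(H,E)$. Let $\T$ be a commutative noetherian $E$-algebra acting on $\Pi$ by continuous $G$-linear maps, and let $\m$ be a maximal ideal with residue field $E$. Let $N_\F\subseteq(\Pi\an)^{\oN_0}$ be the generalised eigenspace for $\m$ and $\eta(1,\F)$. It is a module over $\T\otimes A_\F$, where $T^+$ acts by $\eta(1,\F)\kappa_\F$. Its dual is finite free over $\Lambda_\F$, since Emerton's sheaf is locally finite projective over weight space (see the proof of \cite[Prop.~4.2.36]{Em1}, and \cite[\S3]{BHS1}). Let $\T_\F$ be the image of $\T\otimes A_\F$ in $\End(N_\F)$.

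\begin{hyp}\label{hyp}\
\begin{enumerate}
\item The integer $m:=\dim_E\Hom_G(\pi,\Pi[\m])$ is non-zero.
\item There are compatible deformations of $\rho$ over the rings $\T/\m^k$. For no surjection $\T\to E[\epsilon]/\epsilon^2$ lifting $\T\to\T/\m$ is the induced deformation de Rham at all $v$.
\item If $\eta$ is locally algebraic and $\Hom_{T^+}(\eta,\Pi\an[\m]^{\oN_0})\ne0$, then $\eta=\eta(1,\F)$ for some $\F$.
\item Over each artinian quotient $R'$ of $\T_\F$, the induced deformation of $D_{\rm rig}(\rho_v)[1/t]$ is a successive extension of the $\RR_{R'}(\chi\kappa_\chi)[1/t]$, in the order $\F$.
\end{enumerate}
\end{hyp}

We assume Hypothesis~\ref{hyp} in the rest of this section.

\begin{lm}\label{lm:galois}
Let $R=\T/\m^k$ with $k\ge2$. There are elements $t_\chi\in\m R$, matrices $\nu_\sigma\in\End(D_\sigma)\otimes\m R$ whose entries together generate $\m R$, and lifts $\tilde p_{I,\sigma}\in\End(D_\sigma)\otimes R$ of the $p_{I,\sigma}$, with the following property. For every $\F$ and every artinian quotient $R'$ of $\T_\F/\m^k$ we have
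\[
a_\chi=t_\chi\qquad\text{and}\qquad\nu_\sigma=\sum_Iy_{I,\sigma}\tilde p_{I,\sigma}\qquad\text{over }R'.
\]
\end{lm}
\begin{proof}
Fix $v$ and $\sigma\in\Sigma_v$. Let $\mathcal G$ be the category of $(\varphi,\Gamma)$-modules over $\RR[1/t]$ that are successive extensions of the $\RR(\chi)[1/t]$, $\chi\in\Omega_v$. These have endomorphism ring $E$ and no non-zero maps between them, so $\mathcal G$ is abelian and they are its simple objects. Let $\mathcal D\in\mathcal G$ come from the deformation of $\rho_v$ over $R$.

We recall some facts from \cite[\S\S3.1--3.3]{BHS3}. The functor $\Phi=D_{{\rm pdR},\sigma}$ on $\mathcal G$ is exact, preserves ranks, and has a natural nilpotent endomorphism $\nu_\sigma$. The $R$-module $\Phi(\mathcal D)$ is free, commutes with base change, and has a $\nu_\sigma$-stable flag of direct summands lifting the Hodge flag. A deformation is de Rham if and only if all $\nu_\sigma$ vanish. With the right choice of sign, $\nu_\sigma$ acts on $\Phi(\RR_{R'}(\chi\kappa_\chi)[1/t])$ by the $\sigma$-weight $\sum_{I\ni\chi}y_{I,\sigma}$ of $\kappa_\chi$. By Hypothesis~\ref{hyp}(ii) the entries of all the $\nu_\sigma$ generate $\m R$.

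The functor $\Phi$ identifies $\mathcal G$ with the category of finite-dimensional discrete modules over the pseudocompact algebra $\End(\Phi)$. The quotient of this algebra by its radical is $E^{\Omega_v}$. Lift the idempotents of the quotient to orthogonal idempotents $\epsilon_\chi$. Each $\epsilon_\chi\Phi(\mathcal D)$ is free of rank one over $R$, and we choose a generator lifting $e_\chi$. Let $\tilde p_{I,\sigma}$ be the projector onto $\bigoplus_{\chi\in I}\epsilon_\chi\Phi(\mathcal D)$ along the step of corank $\#I$ of the Hodge flag.

Over $R'$, the step of the filtration in Hypothesis~\ref{hyp}(iv) indexed by $I\in\F$ only involves the $\chi\in I$, and the quotient by it only involves the others. So $\Phi$ takes this step to the image of $\tilde p_{I,\sigma}$. Thus $\nu_\sigma$ preserves two opposite flags, and we know its eigenvalues. This gives the second formula.

Let $R_1$ be the deformation ring of the trivial character of $L_v^\times$, with universal character $\kappa$. The exact functor $Y\mapsto\RR(\chi\kappa)[1/t]\otimes Y$, from $R_1$-modules of finite length to $\mathcal G$, gives a homomorphism $\End(\Phi)\to R_1$ taking $\epsilon_\chi$ to $1$. On $\Ext^1(E,E)$ this functor induces the map $H^1(\RR)\to H^1(\RR[1/t])$, which is injective because $H^0(\RR[1/t]/\RR)=0$. So the homomorphism is surjective. Choose a preimage of $\log\kappa(p)/\mathrm{val}(p)$ in $\epsilon_\chi\End(\Phi)\epsilon_\chi$. It acts on $\epsilon_\chi\Phi(\mathcal D)$ by a scalar $t_\chi\in\m R$. Over $R'$ it acts by $a_\chi$, since $\epsilon_\chi\Phi$ kills all graded pieces except $\RR_{R'}(\chi\kappa_\chi)[1/t]$.
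\end{proof}

\begin{lm}[Breuil--Herzig]\label{lm:extend}
Let $V'\subseteq V$ be in $\C$ with $[V/V':\pi]=0$. Then every map $V'\to\Pi\an[\m^k]$ extends uniquely to $V$.
\end{lm}
\begin{proof}
By Hypothesis~\ref{hyp}(iii), Corollary~\ref{cor:sheaf}(ii) and \eqref{eq:eigen}, no $C(w,\F)$ with $w\ne1$ embeds in $\Pi\an[\m]$. Hence none embeds in $\Pi\an[\m^k]$, which gives uniqueness. For existence we may assume that $V/V'=C(w,\F)$ and, after dividing by its kernel, that the given map is injective. The induction step in the proof of \cite[Prop.~4.8]{BH}, which rests on \cite[Thm.~7.1.1]{Br}, shows that such an injection into $\Pi\an[\m]$ extends to $V$ as soon as no constituent of $\PS(w,\F)$ embeds in $\Pi\an[\m]$. The cohomological assumption made there holds by \cite[Ex.~4.6]{BH}. That argument allows any commutative algebra, and we apply it to $E+\m^k\subseteq\T$ and its maximal ideal $\m^k$.
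\end{proof}

Let $\Pi_\C$ be the object formed by all subrepresentations of the $\Pi\an[\m^k]$, $k\ge1$, that lie in $\C$.

\begin{lm}\label{lm:adjunction}
For an $A_\F$-module $Y$ of finite length, restriction to the functions $1_{\oN_0}\otimes Y$ gives an isomorphism $\Hom(V_\F(Y),\Pi_\C)\cong\Hom_{A_\F}(Y,N_\F)$.
\end{lm}
\begin{proof}
By Lemma~\ref{lm:extend} we may replace $V_\F(Y)$ by $V_\F^{\min}(Y)$. Put $U=\eta(1,\F)\otimes Y$. An element of the right-hand side gives, for some $k$, a $(\g,\oB)$-linear map
\[
\big(U(\g)\otimes_{U(\ob)}U\big)\otimes\C_c^\infty(\oN,E)\longrightarrow\Pi\an[\m^k].
\]
Let $M$ be the kernel of the natural map from $U(\g)\otimes_{U(\ob)}U$ to the $U$-valued polynomial functions on $\oN$. Emerton's adjunction theorem \cite[Thm.~0.13]{Em2} says that the maps $V^{\min}_\F(Y)\to\Pi\an[\m^k]$ correspond bijectively to the elements for which $M\otimes\C_c^\infty(\oN,E)$ goes to zero. We show that this condition always holds.

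Let $M_0\subseteq M$ be the submodule of those $x$ for which $x\otimes\C_c^\infty(\oN,E)$ goes to zero. If $M_0\ne M$, choose a $\oB$-eigenvector $x$ in $M/M_0$. Its weight is algebraic and different from $\lambda$. The image of $x\otimes1_{\oN_0}$ is then a non-zero $T^+$-eigenvector of that weight, which contradicts Hypothesis~\ref{hyp}(iii).
\end{proof}

\begin{prop}\label{prop:embedding}
The socle of $\Pi_\C$ is $\pi^{\oplus m}$. For any embedding $\Pi_\C\hookrightarrow\II^{\oplus m}$ we have $\Pi_\C[\m]\cap\tP^{\oplus m}=(\Pi(\rho)\mx)^{\oplus m}$.
\end{prop}
\begin{proof}
\emph{Step 1:} We treat one refinement. By Lemma~\ref{lm:galois} the maximal ideal of the finite local $\Lambda_\F$-algebra $\T_\F$ is generated by the $y_{I,\sigma}$. So $\T_\F=\Lambda_\F$. We obtain a homomorphism $\theta_\F:\T\to\Lambda_\F$ and elements $\alpha_{\chi,\F}$ of the maximal ideal of $\Lambda_\F$ such that $N_\F$ is a sum of copies of $(A_\F/\fa_\F)^\vee$, where $\fa_\F=(a_\chi-\alpha_{\chi,\F})_\chi$. By Lemmas \ref{lm:extend} and \ref{lm:adjunction} we have $\Hom(\pi,\Pi_\C)=N_\F[\m_A]$, and this space is killed by $\m$. So the number of copies is $m$, and $\Pi_\C$ has socle $\pi^{\oplus m}$.

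Fix an embedding $\Pi_\C\subseteq\II^{\oplus m}$. Lemma~\ref{lm:adjunction} gives a $\T$-linear map $V_\F[\fa_\F]^{\oplus m}\cong V_\F(N_\F)\to\Pi_\C$, which is injective on the socle. By Lemma~\ref{lm:rigid} it differs from the inclusion in $\II^{\oplus m}$ by an element of $\GL_m(\Lambda_\F)$. Hence $\Pi_\C$ contains $V_\F[\fa_\F]^{\oplus m}$, and $\T$ acts on this subobject through $\theta_\F$.

\emph{Step 2:} We glue. Since $V_\cP(Y)$ contains $V^{\min}_{\F'}(Y)$ for each $\F'\supseteq\cP$, we have:
\begin{equation}\label{eq:killed}
\text{if $V_\cP(Y)$ embeds in $\Pi_\C$, then $Y$ embeds in $N_{\F'}$, so $\fa_{\F'}Y=0$.}
\end{equation}
For $\cP\subseteq\F\cap\F'$ apply this to $V_\cP[\fa_\F]$. We find that $\alpha_{\chi,\F}$ and $\alpha_{\chi,\F'}$ agree in $\Lambda_\cP$. Then so do $\theta_\F$ and $\theta_{\F'}$, because $\Lambda_\cP$ acts faithfully on $V_\cP[\fa_\F]$. We obtain elements $\alpha_\chi\in\Lambda$, an ideal $\fa=(a_\chi-\alpha_\chi)_\chi$ of $A$ and a homomorphism $\theta:\T\to\Lambda$.

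The $a_\chi-\alpha_\chi$ form a regular sequence in each $A_\cP$. So $K^\bullet[\fa]$ is quasi-isomorphic to the Koszul cochain complex of $\tP$ for this sequence. Taking cohomology in degree $0$ gives $\tP[\fa]=\sum_\F V_\F[\fa]$. Thus $\Pi_\C$ contains $\tP[\fa]^{\oplus m}$, and $\T$ acts on it through $\theta$.

\emph{Step 3:} We show that $\Pi_\C\cap\tP^{\oplus m}=\tP[\fa]^{\oplus m}$. The quotient $\tP/\tP[\fa]$ embeds in $\tP^{\oplus\#\Omega}$, so its socle has length at most $\#\Omega$. Let $Y'$ be the dual of $E[[a_\chi]]/(a_\chi)_\chi^2$ and let $V'=V_{\cP_0}(Y')$. Then $V'[\fa]=\pi$ and $V'/\pi\cong\pi^{\oplus\#\Omega}$. So $V'$ maps onto the socle of $\tP/\tP[\fa]$. If the claim were false, $\Pi_\C\cap V'^{\oplus m}$ would therefore be larger than $\pi^{\oplus m}$. But this intersection is $V_{\cP_0}(Y)$ for some $Y\subseteq Y'^{\oplus m}$, and $\fa Y=0$ by \eqref{eq:killed}.

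\emph{Step 4:} Let $\fc=\theta(\m)\Lambda$. It remains to prove that $\fa+\fc A=\fh_\rho$. For this it is enough to show that $\alpha_\chi\in\fc$ and $\fc=\mathfrak l$, and we may work modulo $\m_\Lambda^k$ for an arbitrary $k\ge2$. The ring $\Lambda/\m_\Lambda^k$ embeds in $\prod_\F\Lambda_\F/\m_\Lambda^k$, so the formulas of Lemma~\ref{lm:galois} hold in it. The first gives $\alpha_\chi\in\fc$. By the second, $\fc$ is generated by the entries of the matrices $\sum_Iy_{I,\sigma}\theta(\tilde p_{I,\sigma})$. These are congruent to $\sum_Iy_{I,\sigma}p_{I,\sigma}$ modulo $\m_\Lambda\fc$. So $\fc=\mathfrak l+\m_\Lambda\fc$, and we conclude by Nakayama's lemma.
\end{proof}

\section{The finite slope part in the non-critical case}\label{sec:fs}

We show that $\Pi(\rho)\mx$ accounts for the whole finite slope part (Theorem~\ref{thm:abstract}), and we deduce Theorem~\ref{thm:main}.

\subsection{Local setup and results}

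We keep the setting of \S\ref{sec:adjunction} and assume Hypothesis~\ref{hyp}. We call an object \emph{pure} if its socle is $\pi$-isotypic. Every object has a largest subobject without constituent $\pi$, and the quotient by it is pure.

\begin{lm}\label{lm:pure}\
\begin{enumerate}
\item The object $\II/\Pi\fs$ is pure. Every pure object of finite length is a successive extension of subobjects of $\Pi\fs$.
\item The socle of $\II/\tP$ is a sum of representations $C_{I,\sigma}$.
\end{enumerate}
\end{lm}
\begin{proof}
(i) Suppose that $\Pi\fs\subseteq V\subseteq\II$ and $V/\Pi\fs=C(w,\F)$ with $w\ne1$. By Proposition~\ref{prop:glue}(ii) and Corollary~\ref{cor:sheaf}(ii) we have $J^0_{w,\F}(V)\ne0$. By Lemma~\ref{lm:extend}, an embedding of $\pi$ in $\Pi\an[\m]$ extends to an embedding of $V$. In view of \eqref{eq:eigen} this contradicts Hypothesis~\ref{hyp}(iii). So $\II/\Pi\fs$ is pure, and every pure object in which $\pi$ occurs once embeds in $\Pi\fs$. For the second claim take a maximal chain of subobjects with pure quotients. Its graded pieces are pure and contain $\pi$ once.

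(ii) By (i) we have $J^0_{w,\F}(\II)=0$ for $w\ne1$. So $J^0_{w,\F}(\II/\tP)$ embeds in $J^1_{w,\F}(\tP)$, which vanishes if $\ell(w)\ge2$. The case $w=1$ is excluded by Proposition~\ref{prop:glue}(iii).
\end{proof}

Fix a label $(I,\sigma)$ and put $C=C_{I,\sigma}$. It occurs once in $\Pi\fs$, since for each $\F\ni I$ its copy in $V_\F(E)$ already occurs in $V_{\cP_0\cup\{I\}}(E)$. Extend the surjection $\cE_{I,\sigma}\to C$ to a map $\II\to\II_C$. This gives a natural transformation $\omega_C\to\omega$. It is injective on the subobjects of $\Pi\fs$, since those in which $C$ occurs contain $\cE_{I,\sigma}$. By Lemma~\ref{lm:pure}(i) it is injective on all pure objects, and for these we regard $\omega_C(V)$ as a subspace of $\omega(V)$. Recall that $\omega(\II)$ contains the graded module $A^\vee=\omega(\tP)$.

\begin{lm}\label{lm:linear}
Let $\xi\in A^\vee$ be homogeneous of degree one and lie in $\omega_C(\II)$. Then $\xi(y_{I',\sigma'})=0$ for every label $(I',\sigma')$ distant from $(I,\sigma)$.
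\end{lm}
\begin{proof}
\emph{Step 1:} We attach an extension class to any $\xi\in A^\vee$ of degree one. Let $Y_\xi=E+E\xi\subseteq A^\vee$, and let $\II_\xi$ be the largest subobject of $\II$ with $\omega(\II_\xi)=Y_\xi$. It exists because $\tP[\mathrm{Ann}\,Y_\xi]$ is such a subobject. Both $\II/\II_\xi$ and $\II_\xi/\Pi\fs$ are pure. So there is a unique element
\[
[\xi]\in\Hom(\pi,\II/\Pi\fs)=\Ext^1(\pi,\Pi\fs)
\]
that induces $1\mapsto\xi$ after applying $\omega$. It depends linearly on $\xi$.

\emph{Step 2:} For any label $(I',\sigma')$ let $Q=Q_{I',\sigma'}$ be the quotient of $\Pi\fs$ by its largest subobject without constituent $C':=C_{I',\sigma'}$. Its socle is $C'$. It is the sum of the images of the $V_{\F'}(E)$ with $\F'\ni I'$. In each of these we have killed the subobject of type $\F'$ that corresponds to functions without a pole along $Z_{I',\sigma'}$. So the constituents of $Q/C'$ are of the kind considered in Lemma~\ref{lm:distant}(i).

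By Lemma~\ref{lm:kostant} we have $H^0(Q)=0$ and $H^1(Q)\subseteq\pi^\infty$. Hence $\Ext^1(\pi,Q)$ embeds in $\Hom_G(\pi^\infty,H^1(Q))$ and has dimension at most one. It is therefore spanned by the pushout $Q^+$ of $\cE'_{I',\sigma'}$, which is non-split because $\Hom(\pi,Q/C')=0$.

\emph{Step 3:} We show that the image of $[\xi]$ in $\Ext^1(\pi,Q)$ is non-zero if and only if $\xi(y_{I',\sigma'})\ne0$. By linearity we may assume that $\xi$ is dual to one of the variables. The image vanishes if and only if $\II$ has a subobject $V$ with $\omega(V)=Y_\xi$ and $[V:C']=0$. If the variable is an $a_\chi$ or belongs to a vertex other than $I'$, take $V=V_{\F'}(Y_\xi)$ for a suitable $\F'\not\ni I'$. If it is $y_{I',\sigma''}$ with $\sigma''\ne\sigma'$, take $V=V^{\min}_{\F'}(Y_\xi)$ with $\F'\ni I'$. The algebra $\g_{\sigma'}$ acts locally finitely on this representation, but not on $C'$.

Finally let the variable be $y_{I',\sigma'}$, and suppose that the image vanishes. By the cases just treated it vanishes for all other labels too. Intersect the corresponding subobjects with each other and with $V_{\F'}(Y_\xi)$, where $\F'\ni I'$. We get $V\subseteq V_{\F'}(Y_\xi)$ with $\omega(V)=Y_\xi$ and with no constituent attached to a simple reflection. It is an extension of two non-zero subobjects of $\PS(1,\F')$, and both must be $\pi$. So $V$ is locally $\g$-finite, and $\mathfrak t\cap[\g,\g]$ acts semisimply on it. But evaluation at $1$ is a $T$-equivariant surjection from $V$ to $\eta(1,\F')\otimes Y_\xi$, where this action is not semisimple. This is a contradiction.

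\emph{Step 4:} Now suppose that $\xi\in\omega_C(\II)$ and that $\xi(y_{I',\sigma'})\ne0$ for a distant label. As $\II/\II_\xi$ is pure, we have $\xi\in\omega_C(\II_\xi)$. So $C$ occurs in $\II_\xi/\Pi\fs$. This object embeds in $\Pi\fs$, hence it contains $\cE_{I,\sigma}$. We obtain an extension of $\cE_{I,\sigma}$ by $\Pi\fs$, and we let $V$ be its pushout to $Q$. By Step~3, $V$ is an extension of $C$ by $Q^+$.

Let $\F\ni I$ and $s=s_{\#I,\sigma}$. Lemma~\ref{lm:distant} gives $J^1_{s,\F}(Q^+)=0$, so $J^0_{s,\F}(V)$ surjects onto $J^0_{s,\F}(C)\ne0$. But this map factors through $J^0_{s,\F}(\cE_{I,\sigma})\subseteq J^0_{s,\F}(\Pi\fs)=0$, a contradiction.
\end{proof}

\begin{lm}\label{lm:projectors}
Suppose that $\sum_{I'}c_{I'}p_{I',\sigma}=0$, and that $c_{I'}=0$ whenever $(I',\sigma)$ is distant from $(I,\sigma)$. Then $c_{I'}=0$ for all $I'$ incompatible with $I$.
\end{lm}
\begin{proof}
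Let $I'=(I\setminus\{\chi\})\cup\{\chi'\}$ be adjacent to $I$. Consider the coefficient of $e_{\chi'}$ in $p_{I'',\sigma}(e_\chi)$. It vanishes if $\chi\in I''$ or $\chi'\notin I''$. This covers all $I''\ne I'$ that are compatible with or adjacent to $I$. For $I''=I'$ it is non-zero, since otherwise $e_\chi-p_{I',\sigma}(e_\chi)$ would be a non-zero element of $D_{I,\sigma}\cap\Fil_\sigma^{(\#I)}$.
\end{proof}

Let $\fp_I\subseteq A$ be the ideal generated by the $y_{I',\sigma'}$ with $I'$ incompatible with $I$.

\begin{prop}\label{prop:max}
We have $[\Pi(\rho)\mx:C_{I,\sigma}]=\dim_E\cH(\rho)/\fp_I$ for every label. The socle of $\II/\Pi(\rho)\mx$ is contained in $\tP/\Pi(\rho)\mx$.
\end{prop}
\begin{proof}
Let $C=C_{I,\sigma}$ and $\Theta=\omega_C(\II)\cap\cH(\rho)^\vee$. This is an $A$-module, because each element of $A$ extends to an endomorphism of $\II$. For $\F\ni I$, counting multiplicities gives $\omega_C(V_\F)=\omega(V_\F)$. Summing over these $\F$ we get $A^\vee[\fp_I]\subseteq\omega_C(\tP)$. Therefore
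\[
\cH(\rho)^\vee[\fp_I]\subseteq\omega_C(\Pi(\rho)\mx)\subseteq\Theta .
\]
We claim that these inclusions are equalities. Otherwise choose $f\in\Theta$ of minimal degree that is not killed by $\fp_I$. Its homogeneous part of top degree is not killed by $\fp_I$ either, since we could otherwise subtract it. Multiplying $f$ by a suitable monomial and subtracting a constant, we obtain $\xi\in\Theta$, homogeneous of degree one, with $\fp_I\xi\ne0$. As $\xi\in\cH(\rho)^\vee$ we have $\sum_{I'}\xi(y_{I',\sigma})p_{I',\sigma}=0$. Lemmas \ref{lm:linear} and \ref{lm:projectors} now give $\fp_I\xi=0$. This proves the claim, and with it the first statement.

Let $\Pi(\rho)\mx\subseteq V\subseteq\II$ with irreducible quotient, and suppose that $V\not\subseteq\tP$. By Lemma~\ref{lm:pure}(ii) the quotient is some $C=C_{I,\sigma}$. Then $\omega(V)=\cH(\rho)^\vee$, so $\omega_C(V)\subseteq\Theta=\omega_C(\Pi(\rho)\mx)$, which is absurd.
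\end{proof}

\begin{thm}\label{thm:abstract}
Under Hypothesis~\ref{hyp} we have $\Pi\an[\m]\FS\cong(\Pi(\rho)\mx)^{\oplus m}$.
\end{thm}
\begin{proof}
By Propositions \ref{prop:embedding} and \ref{prop:max}, the quotient $\Pi_\C[\m]/(\Pi(\rho)\mx)^{\oplus m}$ has zero socle, so it is zero. It remains to exclude constituents outside $\C$.

Suppose that $V\subseteq\Pi\an[\m]$ is an extension of $C'$ by $V'\in\C$, where $C'\notin\C$ is an irreducible subquotient of a principal series induced from a locally algebraic character. By \cite{OS} we have $C'=\F_P^G(M,\pi_P)$, with $M$ simple and $\pi_P$ an irreducible subrepresentation of a smooth principal series of $M_P$. So $C'$ embeds in some $\Ind_B^G\mu\psi$, with $\mu$ algebraic and $\psi$ smooth. The space $H^0(\ob,C'\otimes\mu^{-1})_{\oN}$ is non-zero, since the sections supported in the open cell of $P\backslash G$ contribute the Jacquet module of $\pi_P$. By Lemma~\ref{lm:geometric} it is finite-dimensional, with characters among the $\psi_u$.

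Hence $J^0_\eta(C')\ne0$ for some $\eta=\mu\psi_u\delta_{\oB}^{-1}$. If $\eta$ were of the form $\eta(w,\F)$, then so would be $\mu\psi$, and $C'$ would lie in $\C$. So $J^1_\eta(V')=0$ by Corollary~\ref{cor:sheaf}(ii), and $J^0_\eta(V)\ne0$. By \eqref{eq:eigen} this contradicts Hypothesis~\ref{hyp}(iii).
\end{proof}

\subsection{Global applications}\label{sec:global}

We check Hypothesis~\ref{hyp} for spaces of $p$-adic automorphic forms.

\medskip

We need two facts on the trianguline variety $X_{\rm tri}$ of \cite[\S2]{BHS1}. To a character $\eta=(\eta_i)_i$ of the diagonal torus attach the parameter $\delta=(\eta_i\varepsilon^{n-i})_i$. Suppose that $\eta$ is locally algebraic, that $\rho_v$ is generic and non-critical, and that $(\rho_v,\delta)\in X_{\rm tri}$. First, $\eta=\eta(1,\F)$ for some $\F$. Second, over each artinian quotient of the local ring of $X_{\rm tri}$ at this point, $D_{\rm rig}[1/t]$ has a triangulation with the tautological parameter. Both facts are consequences of the global triangulation theorem \cite[\S6.3]{KPX}; see \cite[\S3.7]{BHS3}.

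\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\rho=(r_{\tilde v})_v$ and $\Pi=\hS(\varepsilon^{1-n})$. A small enough open subgroup of $G$ acts freely on the double coset space defining $\hS$, so $\Pi$ is as in \S\ref{sec:adjunction}. Let $\T$ be the completed Hecke algebra with $p$ inverted, and let $\m$ be the maximal ideal given by $r$. The ring $\T$ is noetherian, and it is topologically generated by the values of a conjugate self-dual pseudocharacter of $\Gal(\overline F/F)$. As $r$ is absolutely irreducible, over $\T/\m^k$ this is the trace of a deformation of $r$. Hypothesis~\ref{hyp}(i) holds because $r$ is automorphic.

A non-zero tangent vector of $\T$ at $\m$ gives a non-zero class in $H^1(F^+,\mathrm{ad}\,r)$. If the deformation is de Rham above $p$, this class lies in $H^1_g$. By base change \cite{Lab}, $r$ comes from a regular algebraic conjugate self-dual automorphic representation of $\GL_n(\mathbb A_F)$, which is cuspidal since $r$ is irreducible. Its local components are generic, so $H^1_g=H^1_f$ by local-global compatibility (see \cite{Car}, \cite{Allen}). Finally, \cite[Thm.~A]{Thorne} says that $H^1_f(F^+,\mathrm{ad}\,r)=0$ for such an $r$ if its restriction to $F(\zeta_{p^\infty})$ is absolutely irreducible. This proves Hypothesis~\ref{hyp}(ii).

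Consider the eigenvariety, that is, the schematic support of the sheaf attached to Emerton's Jacquet module of $\Pi\an$. It is reduced, and numerically non-critical classical points accumulate at each point with locally algebraic character (\cite[Prop.~3.9]{Che}; see also the arguments of \cite[\S3]{BHS1}). Its completed local ring at $(r,\eta(1,\F))$ is $\T_\F$. Near a point $(r,\eta)$ with $\eta$ locally algebraic, the pseudocharacter comes from a family of representations, again because $r$ is absolutely irreducible. The restriction of this family at $\tilde v$, together with $\delta$, lies in $X_{\rm tri}$ at a Zariski dense set of points. So it defines a morphism to $X_{\rm tri}$, and the two facts above give Hypothesis~\ref{hyp}(iii) and (iv). We conclude by Theorem~\ref{thm:abstract} and Lemma~\ref{lm:finite}.
\end{proof}

\begin{rk}\label{rk:auto}
If $r$ becomes reducible over $F(\zeta_{p^\infty})$, then $r\cong r\otimes\psi$ for a non-trivial character $\psi$ of $\Gal(F(\zeta_{p^\infty})/F)$ of finite order. If $r$ is crystalline above $p$, then $\psi$ is unramified there. This cannot happen when $p$ is unramified in $F$.
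\end{rk}

\subsection{Special cases and examples}\label{sec:examples}

We estimate $\dim\cH(\rho)$ and compare $\Pi(\rho)\mx$ with the representations of \cite{BH} and \cite{Ding}. We consider a single field $L$ of degree $d$, and we identify $\Omega$ with $\{1,\dots,n\}$.

\medskip

Let $y_{I,\sigma}$ act on polynomials in variables $x_{I,\sigma}$ by $\partial/\partial x_{I,\sigma}$. Then $\cH(\rho)^\vee$ is the space of polynomials that are killed by the operators $\sum_Ip_{I,\sigma}\,\partial/\partial x_{I,\sigma}$ and in which the vertices of each monomial are pairwise compatible.

Fix $\sigma$ and drop it from the notation. Let $I_0,S\subseteq\Omega$ be disjoint with $\#S=3$, and consider the six sets $I$ with $I_0\subsetneq I\subsetneq I_0\cup S$. Each $p_I$ is the identity on $D_{I_0}$ and vanishes on $\Fil^{(\#I_0+3)}$. It preserves the complement $D_{I_0\cup S}\cap\Fil^{(\#I_0)}$, where it is triangular for the Hodge flag, with diagonal $(1,0,0)$ or $(1,1,0)$. These six $3\times3$ matrices lie in a space of dimension five, so they satisfy a non-trivial linear relation with coefficients $c_I$. The diagonals show that the $c_I$ with $\#I$ fixed have sum zero. Hence $\sum c_Ip_I=0$, and
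\[
f_{I_0,S}:=\sum_Ic_Ix_I\in\cH(\rho)^\vee .
\]
All six coefficients are non-zero. Indeed, each of the six sets is distant from exactly one other. If one coefficient vanishes, then Lemma~\ref{lm:projectors} and the vanishing of the sum show that the three coefficients of the other cardinality vanish. Repeating the argument, all six vanish. In particular $f_{I_0,S}$ is unique up to a scalar.

\begin{prop}\label{prop:size}
We have $n!/3^n\le\dim_E\cH(\rho)\le n!\,d^{n-1}$, and $\cH(\rho)$ is non-zero in degree $\lfloor n/3\rfloor$.
\end{prop}
\begin{proof}
Write $n=3k+e$ with $0\le e\le2$. For the lower bound we may assume that $k\ge1$. Consider the $n!/(e!\,6^k)$ ordered partitions $\Omega=S_0\sqcup\dots\sqcup S_k$ with $\#S_0=e$ and $\#S_j=3$ for $j\ge1$, and put $I_j=S_0\cup\dots\cup S_{j-1}$. By the Leibniz rule the product $\prod_{j=1}^kf_{I_j,S_j}$ lies in $\cH(\rho)^\vee$.

Use a lexicographic order on monomials in which $x_I$ comes before $x_{I'}$ if $\#I<\#I'$, or if $\#I=\#I'$ and $I$ has the smaller sum. The leading monomial of the product is $\prod_jx_{I_j\cup\{\min S_j\}}$. This monomial determines the partition up to the choice of each $\min S_j$ among at most three elements. So we get at least $n!/(e!\,18^k)\ge n!/3^n$ different leading monomials.

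For the upper bound fix $\F$. Attach to each monomial of $\Lambda$ the refinement $\F'$ that contains its vertices and is nearest to $\F$. Listing the $\F'$ by distance gives a filtration of $\Lambda$ by ideals. The graded piece for $\F'$ is the ideal of $\Lambda_{\F'}$ generated by the products $\prod_{I\in\F'\setminus\cQ(\F')}y_{I,\sigma_I}$, and there are at most $d^{n-1}$ of these. We conclude because $\mathfrak l$ maps onto the maximal ideal of $\Lambda_{\F'}$.
\end{proof}

Now assume Hypothesis~\ref{hyp}. For $n=2$ we have $\cH(\rho)=E$, so $\Pi(\rho)\mx=\Pi(\rho)\fs$ by Lemma~\ref{lm:pure}(i). Thus for $\GL_2(L)$ the representation of Breuil and Herzig already gives the whole finite slope part.

For $n=3$ the space $\cH(\rho)^\vee$ is spanned by $1$ and the $d$ linear forms $f_{\varnothing,\Omega}$, since a non-zero quadratic form in the latter contains a product of incompatible variables. We have $\cH(\rho)/\fp_I=E$ for every label. By Lemma~\ref{lm:pure}(i) and Proposition~\ref{prop:max}, $\Pi(\rho)\mx$ is an extension of $\pi^{\oplus d}$ by $\Pi(\rho)\fs$. These are exactly the constituents of Ding's $\pi_1(\rho)$.

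For $n\ge4$ and $\#I=1$, the forms $f_{I,S}$ and Proposition~\ref{prop:max} show that $C_{I,\sigma}$ occurs at least twice in $\Pi(\rho)\mx$. It occurs once in $\pi_1(\rho)$. The $2^n-1$ projectors $p_{I,\sigma}$ lie in a Borel subalgebra, so the part of $\cH(\rho)$ of degree $\le1$ already has dimension at least $[\pi_1(\rho):\pi]$. By Proposition~\ref{prop:size} there are further copies of $\pi$ as soon as $n\ge6$.

\begin{rk}\label{rk:hodge}
The ideal $\fh_\rho$ does not change if, for each $\sigma$ separately, we move the Hodge flag of $D_\sigma$ by a diagonal matrix. So neither does $\Pi(\rho)\mx$. Only one diagonal torus, common to all $\sigma$, acts by automorphisms of the Deligne--Fontaine module. For $L\ne\qp$ the remaining $(d-1)(n-1)$ Hodge parameters are therefore invisible in the finite slope part.
\end{rk}

\section{Critical representations}\label{sec:critical}

We obtain lower bounds for all multiplicities in the critical crystalline case, by approximating $r$ with non-critical points of a patched deformation space.

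\medskip

Let $r$ be as in Theorem~\ref{thm:introcrit}, and let $\C$ be the category attached to $(r_{\tilde v})_v$. Theorem~\ref{thm:introcrit} follows from Lemma~\ref{lm:finite}, Proposition~\ref{prop:size} and the next result.

\begin{thm}\label{thm:critical}
There are a non-critical crystalline family $\rho'$, with the same Frobenius eigenvalues and Hodge--Tate weights as $(r_{\tilde v})_v$, and a subrepresentation $W\in\C$ of $\hS\an[\m_r](\varepsilon^{1-n})$, such that $[W:C]\ge m\,[\Pi(\rho')\mx:C]$ for all irreducible $C$.
\end{thm}

We recall what we need from the patching construction (\cite[\S\S2, 4]{CEG}, \cite[\S3]{BHS1}, \cite[\S5]{BHS3}), twisting by $\varepsilon^{1-n}$ throughout. Let $\mathcal O$ be the ring of integers of $E$ and let $G_0=\prod_v\GL_n(\mathcal O_{L_v})$. There are a power series ring $S_\infty$ over $\mathcal O$, an $S_\infty$-algebra $R_\infty$ that is a power series ring over a completed tensor product of local framed deformation rings, and a unitary Banach representation $\Pi_\infty$ of $G$ with an action of $R_\infty$. The dual of its unit ball $\Pi_\infty^0$ is finite projective over $S_\infty[[G_0]]$. For a point $x:R_\infty\to\mathcal O$ let $\fp_x$ be its kernel and $\mathfrak q_x$ the preimage of $\fp_x$ in $S_\infty$.
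\begin{enumerate}
\item[(a)] The representation $r$ gives a point $x$ with $\Pi_\infty[\fp_x]=\hS[\m_r](\varepsilon^{1-n})$. The space $\Pi_\infty[\mathfrak q_x]$ is a direct summand of $\hS(\varepsilon^{1-n})$, and $R_\infty$ acts on it through the Hecke algebra.
\item[(b)] The dual $N_\infty$ of $\Hom_{G_0}(L(\lambda),\Pi_\infty)$ is finite projective over $S_\infty[1/p]$. The ring $R_\infty[1/p]$ acts on it through its crystalline quotient $R^{\rm cr}$ with the given weights, which is regular at $x$ and has the same dimension as $S_\infty[1/p]$. The spherical Hecke algebra of $G$ acts through the characteristic polynomials of the crystalline Frobenii.
\item[(c)] The eigenvariety of $\Pi_\infty$ is reduced and maps to the trianguline variety.
\end{enumerate}

\begin{lm}\label{lm:limit}
Let $V\in\C$ and let $x_j\to x$ be a convergent sequence of $\mathcal O$-points of $R_\infty$. If $\dim\Hom_G(V,\Pi_\infty[\fp_{x_j}])\ge e$ for all $j$, then $\dim\Hom_G(V,\Pi_\infty[\fp_x])\ge e$.
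\end{lm}
\begin{proof}
We first note that $V$ is the sum of the $G$-translates of a BH-subspace. This property is stable under extensions, so we may take $V=C(w,\F)$. This subspace of $\PS(w,\F)$ is stable under multiplication by locally constant functions on $B\backslash G$. Each of its elements is therefore a finite sum of translates of elements of $V$ that are supported on $B\oN_0$ and rigid analytic on $\oN_0$, as in the proof of \cite[Prop.~3.1]{BH}.

We may enlarge the BH-subspace so that it is stable under a compact open subgroup. By \cite[Lemma~3.15]{BH}, the $G$-translates of its unit ball then span an open lattice $V^0$. Every continuous equivariant map $V\to\Pi_\infty$ is bounded on $V^0$. The unit ball is precompact in $V$, so each $V^0/p^k$ is a finitely generated smooth $\mathcal O[G]$-module.

For each $j$ choose $e$ equivariant maps $V^0\to\Pi^0_\infty[\fp_{x_j}]$ that are linearly independent modulo a uniformiser. For fixed $k$ and large $j$, their reductions modulo $p^k$ lie in $\Hom_G(V^0/p^k,(\Pi_\infty^0/p^k)[\fp_x])$. This set is finite, since the target is admissible. By a diagonal argument a subsequence of these $e$-tuples converges uniformly on $V^0$. The limits are linearly independent and are killed by $\fp_x$.
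\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
\emph{Step 1:} We find nearby points to which Theorem~\ref{thm:abstract} applies. By (b) the module $N_\infty$ is maximal Cohen--Macaulay over $R^{\rm cr}$ at $x$, so it is free near $x$, of rank $m$. The Hecke algebra acts semisimply on classical forms, so $N_\infty/\mathfrak q_x$ is a semisimple $R^{\rm cr}$-module. Hence $R^{\rm cr}$ is unramified over $S_\infty[1/p]$ at $x$, and so near $x$ (compare \cite{Allen}).

Near $x$, after choosing eigenvectors of Frobenius, the Frobenius eigenvalues and the Hodge flags define a map from the rigid space of $R^{\rm cr}$ to the product of a torus and of the flag varieties of the $D_\sigma$. This map is smooth (see \cite[\S3.3]{Kis}), hence open on $E$-points. So there is a sequence of $\mathcal O$-points $x_j\to x$ of $R^{\rm cr}$ at which the local representations $\rho_j$ are non-critical and have the same Frobenius eigenvalues as at $x$.

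For large $j$ the data $\Pi=\Pi_\infty[\mathfrak q_{x_j}]$, $\T=(R_\infty/\mathfrak q_{x_j})[1/p]$ and $\m=\fp_{x_j}\T$ satisfy Hypothesis~\ref{hyp} for $\rho_j$. Indeed, (i) holds with the same $m$ by (b) and the local freeness of $N_\infty$. By genericity a de Rham deformation of $\rho_j$ is crystalline, so (ii) follows from unramifiedness. Parts (iii) and (iv) follow from (c) as in \S\ref{sec:global}. Thus $\Pi_\infty[\fp_{x_j}]$ contains $(\Pi(\rho_j)\mx)^{\oplus m}$.

\emph{Step 2:} We pass to the limit. All $\Pi(\rho_j)\mx$ lie in the fixed representation $V_0=\tP[\mathfrak d]$, which has finite length. After passing to a subsequence they have the same Jordan--H\"older multiplicities, and we let $\rho'$ be one of the $\rho_j$. The subquotients of finite sums of copies of $V_0$ form a category equivalent to that of finite modules over a finite-dimensional algebra. For a constituent $C$ of $V_0$ let $V_C$ be its projective cover in this category. Then
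\[
\dim\Hom_G(V_C,\Pi_\infty[\fp_{x_j}])\ge e_C:=m\,[\Pi(\rho')\mx:C].
\]
By Lemma~\ref{lm:limit} there are $e_C$ independent maps $V_C\to\Pi_\infty[\fp_x]\an$. Let $W$ be the sum of their images, for all $C$. As $V_C$ has cosocle $C$, we get $[W:C]\ge\dim\Hom(V_C,W)\ge e_C$.
\end{proof}

\begin{thebibliography}{CEG+16}

\bibitem[All16]{Allen}
P.~Allen. Deformations of polarized automorphic Galois representations and adjoint Selmer groups. \emph{Duke Math. J.} 165, 2016.

\bibitem[BC09]{BC}
J.~Bella\"iche and G.~Chenevier. Families of Galois representations and Selmer groups. \emph{Ast\'erisque} 324, 2009.

\bibitem[BD25]{BD}
C.~Breuil and Y.~Ding. Hodge filtration and crystalline representations of $\GL_n$. arXiv:2512.12153.

\bibitem[BH18]{BH}
C.~Breuil and F.~Herzig. Towards the finite slope part for $\GL_n$. arXiv:1806.02695.

\bibitem[BHS17]{BHS1}
C.~Breuil, E.~Hellmann and B.~Schraen. Une interpr\'etation modulaire de la vari\'et\'e trianguline. \emph{Math. Ann.} 367, 2017.

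\bibitem[BHS19]{BHS3}
C.~Breuil, E.~Hellmann and B.~Schraen. A local model for the trianguline variety and applications. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 130, 2019.

\bibitem[BQ24]{BQ}
C.~Breuil and Z.~Qian. Splitting and making explicit the de Rham complex of the Drinfeld space. arXiv:2407.06651.

\bibitem[Bre19]{Br}
C.~Breuil. $\Ext^1$ localement analytique et compatibilit\'e local-global. \emph{Amer. J. Math.} 141, 2019.

\bibitem[Car12]{Car}
A.~Caraiani. Local-global compatibility and the action of monodromy on nearby cycles. \emph{Duke Math. J.} 161, 2012.

\bibitem[CEG+16]{CEG}
A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\=unas and S.~W.~Shin. Patching and the $p$-adic local Langlands correspondence. \emph{Camb. J. Math.} 4, 2016.

\bibitem[Che05]{Che}
G.~Chenevier. Une correspondance de Jacquet--Langlands $p$-adique. \emph{Duke Math. J.} 126, 2005.

\bibitem[Din24]{Ding}
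Y.~Ding. $p$-adic Hodge parameters in the crystabelline representations of $\GL_n$. arXiv:2407.21237.

\bibitem[Eme]{Em2}
M.~Emerton. Jacquet modules of locally analytic representations of $p$-adic reductive groups II. The relation to parabolic induction. To appear in \emph{J. Inst. Math. Jussieu}.

\bibitem[Eme06]{Em1}
M.~Emerton. Jacquet modules of locally analytic representations of $p$-adic reductive groups I. Construction and first properties. \emph{Ann. Sci. \'Ecole Norm. Sup.} 39, 2006.

\bibitem[HHS24]{HHS}
E.~Hellmann, V.~Hernandez and B.~Schraen. Patching and multiplicities of $p$-adic eigenforms. arXiv:2406.01129.

\bibitem[HTT08]{HTT}
R.~Hotta, K.~Takeuchi and T.~Tanisaki. \emph{$D$-modules, perverse sheaves, and representation theory}. Progress in Mathematics 236, Birkh\"auser, 2008.

\bibitem[Kis08]{Kis}
M.~Kisin. Potentially semi-stable deformation rings. \emph{J. Amer. Math. Soc.} 21, 2008.

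\bibitem[KPX14]{KPX}
K.~Kedlaya, J.~Pottharst and L.~Xiao. Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules. \emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem[Lab11]{Lab}
J.-P.~Labesse. Changement de base CM et s\'eries discr\`etes. In \emph{On the stabilization of the trace formula}, International Press, 2011.

\bibitem[OS15]{OS}
S.~Orlik and M.~Strauch. On Jordan--H\"older series of some locally analytic representations. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem[Tho22]{Thorne}
J.~Thorne. On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations. arXiv:2207.04925.

\end{thebibliography}

\end{document}
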